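\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{On the Structural Stability of Smooth Transonic Flows past Slightly Permeable Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Morawetz showed that a shock-free transonic flow past a profile can be destroyed by an arbitrarily small change of the profile. We prove that an arbitrarily small permeability of the wall removes this instability. The background is any smooth potential flow past an obstacle in $\R^n$ whose supersonic pockets have nonexceptional sonic points and end on convex parts of the wall. We replace the slip condition by Darcy's law. Under an explicit inequality, satisfied by all small positive permeabilities, the linearized mixed type problem is Fredholm of index zero. For flows with a front stagnation point it is invertible for an open and dense set of such permeabilities. Every nearby obstacle then carries a unique nearby shock-free flow, with velocity of class $H^k$, and $k$ can be made arbitrarily large by decreasing the permeability. No symmetry or thinness of the obstacle is assumed, and the supersonic region need not be small. The proof uses a multiplier built from the velocity potential of the background flow.
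\end{abstract}

\begin{center}
\begin{minipage}{5.5in}
Mathematics Subject Classifications 2020: 76H05, 35M12, 35Q31, 76N15.\\
Key words: smooth transonic flows, supersonic pocket, mixed type, multiplier, permeable wall, structural stability.
\end{minipage}
\end{center}

\section{Introduction and main results}

We consider steady flows of a polytropic gas in the exterior $\Omega\subset\R^n$, $n\ge2$, of a bounded obstacle. The domain $\Omega$ is connected, its boundary $\Gamma$ is smooth, and $\nu$ is the unit normal pointing into the obstacle. The velocity $v$ of an isentropic irrotational solution of the steady Euler system satisfies
\begin{equation}\label{euler}
\dv(\rho(v)v)=0,\qquad \operatorname{curl}v=0,\qquad
\tfrac12|v|^2+\tfrac{\gamma}{\gamma-1}A_0\rho(v)^{\gamma-1}=B_0,
\end{equation}
where $\gamma>1$ and $A_0,B_0>0$ are fixed. The pressure is $p(v)=A_0\rho(v)^\gamma$, the sound speed is $c(v)=\sqrt{\gamma p(v)/\rho(v)}$, and the Mach number $|v|/c(v)$ is an increasing function of $|v|$.

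Weng, Xin and Yuan \cite{WXY} proved that the transonic circulatory and spiral flows of Courant and Friedrichs \cite{CF} are structurally stable, provided that a suitable combination of the normal and tangential velocities is prescribed on the supersonic boundary. For the flows of main interest in aerodynamics, in which a supersonic pocket is attached to a profile, the classical result is negative: Morawetz \cite{M56,M64} showed that with the slip condition the perturbation problem is in general not solvable in the class of smooth flows. One is led to ask whether some physically meaningful wall condition makes these flows structurally stable, and how far from the slip condition it has to be. We show that the condition for a porous wall does so, and that it can be arbitrarily close to the slip condition.

The \emph{background flow} is a smooth solution $u$ of \eqref{euler} in $\overline\Omega$ with $u\cdot\nu=0$ on $\Gamma$. We assume that all its derivatives are bounded, that its density is bounded away from zero, and that it tends to a subsonic state $u_\infty$ at infinity. The letters $\rho,p,c,M$ without argument refer to $u$. Put
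\[
q=|u|,\qquad e=u/q,\qquad \Sigma=\{x\in\overline\Omega:M(x)\ge1\},\qquad
\kappa=-e\cdot(e\cdot\nabla)\nu\ \text{ on }\Gamma .
\]
The set $\Sigma$ is compact. The number $\kappa$ is the normal curvature of the wall in the direction of the flow, and is positive for a strictly convex obstacle. As in Bers \cite{Bers}, a sonic point is called exceptional if $\nabla M$ is a multiple of $u$ there. Our assumptions are the following.
\begin{itemize}
\item[(H1)] In a neighborhood of $\Sigma$ one has $u=\nabla\theta$ with a single-valued function $\theta$.
\item[(H2)] No sonic point in $\Omega$ is exceptional, and $\kappa>0$ at the sonic points on $\Gamma$.
\end{itemize}

The perturbed problem is posed as follows. Fix $R$ with $\Gamma\cup\Sigma\subset B_R$ and an integer $k>n/2+1$. The new domain is $\Omega'=\Psi(\Omega)$, where the diffeomorphism $\Psi$ of $\R^n$ is the identity outside $B_R$. Functions on $\Gamma$ are carried to $\Gamma'=\Psi(\Gamma)$ by $\Psi$. The wall has permeability $\sigma\ge0$, and behind it the pressure is $P+\pi$. The function $P$ is given, and the constant $\pi$ adjusts itself so that there is no net transfer of mass. Thus we seek a solution $v$ of \eqref{euler} in $\Omega'$ and a constant $\pi$ with
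\begin{equation}\label{darcy}
\rho(v)\,v\cdot\nu=\sigma\,\bigl(p(v)-P-\pi\bigr)\ \text{ on }\Gamma',\qquad
\int_{\Gamma'}\rho(v)\,v\cdot\nu=0,\qquad v\to U\ \text{ at infinity}.
\end{equation}
The first condition is Darcy's law, and for $\sigma=0$ it is the slip condition. We keep the circulations fixed, that is, we require $(D\Psi)^T(v\circ\Psi)-u$ to be a gradient. The free stream $U$ may differ from $u_\infty$ if $u-u_\infty\in H^k(\Omega)$. By \cite{FG1,FG2} this is the case for $n=3$, and for $n=2$ without circulation. Otherwise we take $U=u_\infty$. For every $\sigma$, the pair $(u,0)$ solves the problem with data $(\Psi,U,P)=(\mathrm{id},u_\infty,p)$, and the size of a perturbation is
\[
\varepsilon=\|\Psi-\mathrm{id}\|_{C^{k+2}}+|U-u_\infty|+\|P-p\|_{H^k(\Gamma)}.
\]

We call $\sigma\in C^\infty(\Gamma)$ \emph{admissible} if $\sigma\ge0$ on $\Gamma$, $\sigma>0$ on $\Sigma\cap\Gamma$, and
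\begin{equation}\label{threshold}
\bigl(k+\tfrac12\bigr)\,\sigma\,|e\cdot\nabla q|<\kappa\qquad\text{at the sonic points on }\Gamma .
\end{equation}
By (H2), every sufficiently small positive $\sigma$ is admissible. With $\cA=\rho(I-c^{-2}u\otimes u)$, the homogeneous linearized problem is
\begin{equation}\label{lin}
\dv(\cA\nabla\phi)=0\ \text{in }\Omega,\qquad
\rho\,\p_\nu\phi+\sigma(\rho\,u\cdot\nabla\phi+\pi)=0\ \text{on }\Gamma,\qquad \int_\Gamma\rho\,\p_\nu\phi=0 .
\end{equation}
We call $\sigma$ \emph{nondegenerate} if every solution with $\nabla\phi\in H^1(\Omega)$ has $\nabla\phi=0$ and $\pi=0$.

\medskip
\noindent{\bf Notation.} We write $G=\Omega\cap B_R$ and $S=\p B_R$. On $S$, $\nu$ is the outer normal of $G$. The mean of $\phi$ over $\Gamma$ is $\av\phi$. Vector fields are identified with first order operators, and $\cA(\xi)=\xi\cdot\cA\xi$.

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and let $\sigma$ be admissible and nondegenerate. There are $\varepsilon_0,\delta_0,C>0$ such that for all data with $\varepsilon\le\varepsilon_0$ the problem \eqref{euler}, \eqref{darcy} has a solution $(v,\pi)$ with $v\in C^1(\overline{\Omega'})$, for which $w=v\circ\Psi-u-(U-u_\infty)$ satisfies
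\begin{equation}\label{mainest}
\|w\|_{H^k(\Omega)}+\|w\|_{H^k(\Gamma)}+|\pi|\le C\varepsilon .
\end{equation}
It is the only solution for which the left side of \eqref{mainest} is at most $\delta_0$. Its sonic points are nonexceptional and lie on a $C^1$ hypersurface. If $u$ is supersonic somewhere, then so is $v$.
\end{theorem}

Nondegeneracy can always be achieved for flows that divide at a nose. We express this by one more assumption.
\begin{itemize}
\item[(H3)] The subsonic region $\Omega\setminus\Sigma$ is connected, and $u|_\Gamma$ has an isolated zero $x_s$ at which a local potential of $u$, restricted to $\Gamma$, has a local minimum.
\end{itemize}

\begin{theorem}\label{generic}
Assume {\rm(H1)--(H3)}. The nondegenerate permeabilities form an open and dense subset of the admissible ones in the $C^\infty$ topology. Any admissible $\sigma$ becomes nondegenerate after the addition of a suitable arbitrarily small nonnegative function, supported in a prescribed neighborhood of $x_s$.
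\end{theorem}

\begin{corollary}\label{cor}
Assume {\rm(H1)--(H3)}. For every $k>n/2+1$ there are permeabilities $\sigma$, arbitrarily small in $C^\infty(\Gamma)$ and supported in any given neighborhood of $(\Sigma\cap\Gamma)\cup\{x_s\}$, for which the conclusions of Theorem \ref{main} hold.
\end{corollary}

\begin{remark}
For $n=2$ one has $\det\nabla u=-|\nabla q-(e\cdot\nabla q)e|^2$ at a sonic point. So a sonic point is nonexceptional exactly when the hodograph map has a smooth local inverse there. Hence (H1) and (H2) hold for flows with pockets on convex arcs which are obtained from a regular solution in the hodograph plane. See \cite{Lighthill,Bers,BGK} for this method of construction.
\end{remark}

\begin{remark}
For a circulatory flow, the boundary condition of \cite{WXY} on the inner circle has the same principal part as the one in \eqref{lin}, with their constant $l_0$ equal to $\sigma q$. Their theorem requires $l_0^2\ge M^2-1$. Here $\sigma q$ may be as small as we wish, whatever the Mach number in the pocket.
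\end{remark}

\begin{remark}
The following heuristic, which is not used in the proofs, explains \eqref{threshold}. A wave in a planar pocket is reflected infinitely often between the wall and the sonic line as it approaches the rear sonic point. Let $\beta=\sqrt{M^2-1}\ll\sigma q$ at a point of reflection. To first order, one round trip multiplies the wave number by $1+2\beta|e\cdot\nabla q|/(q\kappa)$ and the amplitude by $1-2\beta/(\sigma q)$. The product of the amplitude and the $(k+\frac12)$th power of the wave number decreases exactly when \eqref{threshold} holds. We therefore expect the constant $k+\frac12$ to be optimal, but we do not prove this.
\end{remark}

\begin{remark}
The theorems assume a background flow and concern irrotational perturbations. In particular, gas entering through the wall is taken to have the same entropy and Bernoulli constant as the stream. The function $P$ is close to the wall pressure of $u$, and is in general not constant. The number $\varepsilon_0$ depends on $\sigma$, and nothing is claimed in the limit $\sigma\to0$.
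\end{remark}

The early theory of flows with a local supersonic region, including the controversy which Morawetz's theorem settled, is described in \cite{Bers}. Closed boundary value problems for linear mixed type equations were later solved in classes that admit singularities, see \cite{LMP}. Most positive results on smooth flows concern a sonic surface that separates an entrance from an exit. Wang and Xin \cite{WX} constructed flows of Meyer type in nozzles with a flat throat, and Weng and Xin \cite{WengXin} treated three-dimensional flows driven by an external force. The stability theorem of \cite{WXY} was extended to helical perturbations by Ke and Weng \cite{KW}, and recently to general three-dimensional perturbations of inward spiral flows by Weng and Yang \cite{WY}. These stability results allow vorticity, but their backgrounds depend on one variable, and the multipliers are found from ordinary differential equations.

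The work closest to ours is that of Kuz'min \cite{K01,K02}. He had the idea of preventing shocks in a local supersonic region by a damping condition of oblique derivative type on part of the wall, and proved a perturbation theorem of this kind for a planar model problem. Porous surfaces have also been studied in aerodynamics as a means of weakening shocks \cite{ST}. To our knowledge, Theorems \ref{main} and \ref{generic} are the first stability results for general flows with supersonic pockets past an obstacle, for the exact equation, in any dimension, and with arbitrarily small permeability.

Our estimates belong to Friedrichs' method of multipliers \cite{Fr}. We use the multiplier $e^{-N\theta}Y\cdot\nabla\phi$, where $Y$ is a correction of $u$. For large $N$ the weight gives positivity at all supersonic points, and in all directions except that of the flow at sonic points. In that one direction the sign is decided by $Y\cdot\nabla M$ and by commutator terms that grow with $k$, much as in radial point estimates \cite{Vasy}. If $Y$ is tangent to the wall, the sign is wrong at the rear end of the pocket. But $M$ increases towards a convex wall, so the sign can be corrected by giving $Y$ a normal component $\ell$. Darcy's law keeps the boundary terms positive as long as $\ell<2/\sigma$. This is why a smaller permeability gives more regularity. We then compute the index by deforming the operator to the resolvent of a hyperbolic problem. Generic invertibility follows from unique continuation, in the manner of \cite{Uh}.

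Section \ref{sec2} constructs the multiplier. Section \ref{sec3} contains the linear theory and the proof of Theorem \ref{main}. Theorem \ref{generic} is proved in Section \ref{sec4}.

\section{Some properties of the background flow}\label{sec2}

Throughout, (H1) and (H2) hold and $\sigma$ is admissible. We extend $\theta$ smoothly from a neighborhood of $\Sigma$ to $\overline G$, and we extend $\nu$ as a unit field to a collar of $\Gamma$. Let
\[
L\phi=-\dv(\cA\nabla\phi),\qquad B\phi=\rho\,\p_\nu\phi+\sigma\rho\,u\cdot\nabla\phi .
\]
Where $u\ne0$ we write $\xi=\xi_1e+\xi_\perp$ with $\xi_\perp\perp e$. Then
\[
\cA(\xi)=\rho\bigl(|\xi_\perp|^2-(M^2-1)\xi_1^2\bigr),\qquad \cA u=\rho(1-M^2)u,\qquad \cA\nu=\rho\nu\ \text{ on }\Gamma.
\]
Differentiating $\cA(e)=\rho(1-M^2)$, we find
\begin{equation}\label{sonic}
\cA e=0,\qquad e\cdot(\p_l\cA)e=-2\rho\,\p_lM\qquad\text{at sonic points}.
\end{equation}
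Differentiating $u\cdot\nu=0$ along $u$ and using $(u\cdot\nabla)u=q\nabla q$, we obtain
\begin{equation}\label{curv}
\p_\nu q=\kappa q\qquad\text{on }\Gamma\cap\{u\neq0\}.
\end{equation}

For a vector field $X$ vanishing near $S$, integration by parts gives
\begin{equation}\label{identity}
\int_GL\phi\,X\phi=\int_GK_X(\nabla\phi)+\int_\Gamma\mathcal G_X(\nabla\phi),
\end{equation}
where, with summation over repeated indices,
\[
K_X(\xi)=\cA^{ir}\,\p_iX^l\,\xi_r\xi_l-\tfrac12\p_l(\cA^{ir}X^l)\,\xi_i\xi_r,\qquad
\mathcal G_X(\xi)=\tfrac12(X\cdot\nu)\cA(\xi)-\rho(\nu\cdot\xi)(X\cdot\xi).
\]
If $X=e^{-N\theta}Y$, then $\mathcal G_X=e^{-N\theta}\mathcal G_Y$, and near $\Sigma$ we have $K_X=e^{-N\theta}(K_Y+N\mathcal E)$ with
\begin{align}
\mathcal E(\xi)&=\tfrac12(Y\cdot u)\cA(\xi)-(\cA u\cdot\xi)(Y\cdot\xi)\notag\\
&=\tfrac12\rho q\Bigl[Y_1\bigl((M^2-1)\xi_1^2+|\xi_\perp|^2\bigr)+2(M^2-1)\,\xi_1\,Y_\perp\cdot\xi_\perp\Bigr].\label{E}
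\end{align}

Higher derivatives will be taken along the fields $Z_l=\mathbf e_l-\chi_0\,(\mathbf e_l\cdot\nu)\nu$, $1\le l\le n$. Here $\mathbf e_l$ is the standard basis, and $\chi_0$ is a smooth function with values in $[0,1]$, supported in the collar and equal to $1$ exactly on $\Gamma$. These fields span $\R^n$ off $\Gamma$. On $\Gamma$ they are tangent, and $\sum Z_l\otimes Z_l$ is the tangential projection. On $\Sigma$ put
\[
s_0=\sum_l(Z_l\cdot e)^2>0,\qquad H=s_0^{-1}\sum_l(Z_l\cdot e)(Z_l\cdot\nabla M).
\]
Then $H=e\cdot\nabla M$ on $\Sigma\cap\Gamma$.

\begin{lemma}\label{Y}
There is a smooth vector field $Y$ on $\overline G$, vanishing near $S$, such that
\begin{itemize}
\item[\rm(Y1)] $Y_1>\sqrt{M^2-1}\,|Y_\perp|$ on $\Sigma$;
\item[\rm(Y2)] $Y\cdot\nabla M+2jHY_1>0$ at all sonic points, for $0\le j\le k$;
\item[\rm(Y3)] on $\Gamma$, $Y=u+\ell\nu$ with $\ell>0$ and $\ell\,(M^2-1+\sigma^2q^2)<2\sigma q^2$.
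\end{itemize}
For such a field there are $c_0,C>0$ with
\begin{equation}\label{bdry}
\mathcal G_Y(\xi)\ge c_0|\xi|^2-C(\nu\cdot\xi+\sigma u\cdot\xi)^2\qquad\text{on }\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
The conditions are pointwise and convex in $Y$. They are imposed on closed sets, and the inequalities are strict. By a partition of unity it therefore suffices to find a local field which satisfies them at one given point and has the form $u+\ell\nu$ on $\Gamma$.

At a subsonic point off $\Gamma$ take $Y=0$, and at a supersonic point off $\Gamma$ take $Y=u$. At a sonic point off $\Gamma$ take $Y=u+a(\nabla M)_\perp$ with a large constant $a$. This satisfies (Y2), because $(\nabla M)_\perp\neq0$ by (H2). At a point of $\Gamma$ which is not sonic take $Y=u+\ell\nu$ with a small constant $\ell>0$. Here (Y3) holds since either $M<1$ or $\sigma q>0$.

At a sonic point of $\Gamma$ take $Y=u+\ell\nu$ again. Then (Y1) is clear and (Y3) reads $0<\ell<2/\sigma$. By \eqref{curv},
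\[
Y\cdot\nabla M+2jHY_1=q\,\frac{dM}{dq}\,\bigl[(2j+1)\,e\cdot\nabla q+\ell\kappa\bigr].
\]
So we need $(2k+1)|e\cdot\nabla q|/\kappa<\ell<2/\sigma$, and such an $\ell$ exists by \eqref{threshold}.

Finally let $\xi=\eta-\sigma(u\cdot\eta)\nu$ with $\eta$ tangent to $\Gamma$. Then
\[
2\mathcal G_Y(\xi)=\ell\cA(\eta)+\rho\sigma(2-\ell\sigma)(u\cdot\eta)^2 .
\]
The eigenvalues of this form are $\rho\ell$, for $\eta\perp u$, and $\rho[2\sigma q^2-\ell(M^2-1+\sigma^2q^2)]$. They are positive by (Y3). Thus $\mathcal G_Y$ is positive on the hyperplane $\nu\cdot\xi+\sigma u\cdot\xi=0$, and \eqref{bdry} follows by compactness.
\end{proof}

Let $0\le j\le k$. For $\alpha\in\{1,\dots,n\}^j$ write $Z^\alpha=Z_{\alpha_1}\cdots Z_{\alpha_j}$. For a symmetric tensor $T$ of order $j+1$ define the vectors $T_\alpha=T(\cdot,Z_{\alpha_1},\dots,Z_{\alpha_j})$ and the contraction $\tr T=\cA^{il}T_{il\cdots}$. Define linear forms $C_\alpha$ by
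\[
[Z^\alpha,L]\phi=C_\alpha(D^{j+1}\phi)+\text{terms of order at most }j .
\]
For $j=0$ we set $\tr T=0$ and $C_\alpha=0$. The following quadratic form governs the estimate of order $j+1$:
\[
\mathcal Q_N(T)=N\Bigl(\sum_\alpha\mathcal E(T_\alpha)+|\tr T|^2\Bigr)+\sum_\alpha\Bigl(K_Y(T_\alpha)+C_\alpha(T)\,Y\cdot T_\alpha\Bigr).
\]

\begin{proposition}\label{positive}
There are $N_0,c_0>0$ such that $\mathcal Q_N(T)\ge c_0|T|^2$ on $\Sigma$ for all $N\ge N_0$ and $0\le j\le k$.
\end{proposition}

\begin{proof}
Write $\mathcal Q_N=N\mathcal Q'+\mathcal Q''$. By \eqref{E} and (Y1), $\mathcal E$ is positive definite at supersonic points and is a positive multiple of $|\xi_\perp|^2$ at sonic points. So $\mathcal Q'\ge0$ on $\Sigma$. By compactness it suffices to prove that $\mathcal Q''(T)>0$ whenever $T\ne0$ and $\mathcal Q'(T)=0$.

Let $\mathcal Q'(T)=0$ at a supersonic point. Then all $T_\alpha$ vanish, and off $\Gamma$ this gives $T=0$. On $\Gamma$ it shows that the components of $T$ with at most one normal index vanish. Since $\cA\nu=\rho\nu$, the equation $\tr T=0$ expresses every other component through components with two fewer normal indices. So again $T=0$.

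Let $\mathcal Q'(T)=0$ at a sonic point. Then each $T_\alpha$ is parallel to $e$, and we claim that $T$ is a multiple of $e^{\otimes(j+1)}$. Off $\Gamma$ this follows from the symmetry of $T$. On $\Gamma$ use an orthonormal basis $e,\tau_2,\dots,\tau_{n-1},\nu$. A component with at most one index $\nu$ vanishes unless all its indices are $e$. The equation $\tr T=0$ reads $T(\nu,\nu,\dots)=-\sum_iT(\tau_i,\tau_i,\dots)$, and the claim follows by induction on the number of indices $\nu$.

It remains to evaluate $\mathcal Q''$ at $T=e^{\otimes(j+1)}$. We have $T_\alpha=\prod_i(Z_{\alpha_i}\cdot e)\,e$, and $K_Y(e)=\rho\,Y\cdot\nabla M$ by \eqref{sonic}. The principal part of $[Z,L]$ is $-(Z\cA^{il})\p_i\p_l+2\cA^{ir}(\p_iZ^l)\p_r\p_l$. By \eqref{sonic}, its value on $e\otimes e$ is $2\rho\,Z\cdot\nabla M$. Hence
\[
C_\alpha(T)=2\rho\sum_{i=1}^j(Z_{\alpha_i}\cdot\nabla M)\prod_{r\ne i}(Z_{\alpha_r}\cdot e).
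\]
Summing over $\alpha$ we get $\mathcal Q''(T)=\rho\,s_0^j\,(Y\cdot\nabla M+2jHY_1)$, which is positive by (Y2).
\end{proof}

We now fix $N=N_0$ and $X=e^{-N\theta}Y$. By continuity, all the forms $\mathcal Q_N$ are uniformly positive on a neighborhood $O$ of $\Sigma$ in $\overline G$ on which $\nabla\theta=u$. By (Y1), $X\cdot\xi\ne0$ whenever $\xi\ne0$ and $\cA(\xi)\le0$. So we can also fix a small constant $m>0$ with
\begin{equation}\label{hyp}
(X\cdot\xi)^2+4m\,\cA(\xi)>0\qquad\text{on }\overline G,\ \ \xi\ne0 .
\end{equation}

\section{Smooth transonic flows past a permeable obstacle}\label{sec3}

\subsection{Linearized problem}

We first reduce the problem to the bounded domain $G$. Let $E=\{|x|>R\}$ and $F(v)=\rho(v)v$, so that $F'(u)=\cA$.

\begin{lemma}\label{exterior}
Let $i\in\{k-1,k\}$. For $(\varphi,U)$ near $(0,u_\infty)$ in $H^{i+1/2}(S)\times\R^n$ there is a unique $\chi$, with $\nabla\chi$ small in $H^i(E)$ and $\chi=\varphi-(U-u_\infty)\cdot x$ on $S$, such that $v=u+U-u_\infty+\nabla\chi$ solves \eqref{euler} in $E$ and has zero mass flux through $S$. Both $\nabla\chi$ and
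\[
\mathcal N(\varphi,U)=(F(v)-F(u))\cdot\nu\in H^{i-1/2}(S)
\]
depend smoothly on $(\varphi,U)$. Moreover $\mathcal N(0,u_\infty)=0$ and $\p_\varphi\mathcal N(0,u_\infty)=-\Lambda$, where $\Lambda$ is a symmetric nonnegative pseudodifferential operator of order one with positive principal symbol and $\Lambda1=0$.
\end{lemma}

As in Section 1, $U=u_\infty$ is kept fixed if $u-u_\infty\notin H^k(\Omega)$.

\begin{proof}
Since $i>n/2$, the field $\widetilde F=F(v)-F(u)-F(U)+F(u_\infty)$ is a smooth function of $(\nabla\chi,U)$ with values in $H^i(E)$. Let $\mathcal V_0$ be the space of functions $\psi$ with $\nabla\psi\in L^2(E)$ and $\psi|_S=0$. Functions that are constant near infinity are dense in $\mathcal V_0$. Also $F(u)$ and constant fields are divergence free and have zero flux through $S$. So the equation and the flux condition together say that $\widetilde F$ is orthogonal to $\nabla\mathcal V_0$ in $L^2(E)$.

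The linearization is the Dirichlet problem in $\mathcal V_0$ for the form $\int_E\cA\nabla\chi\cdot\nabla\psi$, which is uniformly elliptic on $E$. It is uniquely solvable with $\nabla\chi\in H^i$ by the Lax--Milgram lemma and elliptic regularity, so the implicit function theorem applies. The operator $\Lambda$ is the Dirichlet-to-Neumann map of this form, and has the stated properties.
\end{proof}

Write $\p_\cA\phi=\cA\nabla\phi\cdot\nu$ on $S$. For a symmetric matrix function $b$ on $G$ define
\[
\cT_b\phi=\bigl(L\phi-b:D^2\phi,\ \ (B\phi+\sigma\av\phi)|_\Gamma,\ \ (\p_\cA\phi+\Lambda\phi)|_S\bigr),\qquad \cT=\cT_0 .
\]
The additive constant in $\phi$ is used to represent $\pi=\av\phi$. A solution of $\cT\phi=0$ in $H^2(G)$ extends through the linear exterior problem to a solution of \eqref{lin}. Conversely, a solution of \eqref{lin} normalized by $\av\phi=\pi$ satisfies $\cT\phi=0$. Thus $\sigma$ is nondegenerate if and only if $\cT$ is injective on $H^2(G)$. We use the norms and spaces
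\[
\tn\phi_j=\|\phi\|_{H^{j+1}(G)}+\|\nabla\phi\|_{H^j(\Gamma)},\qquad
\cY_j=H^j(G)\times H^j(\Gamma)\times H^{j-1/2}(S).
\]

To compute the index we embed $\cT_b$ in a family. Fix a constant $\sigma_0>0$ so small that (Y3) and \eqref{bdry} hold, uniformly, for the permeabilities $\sigma_t=\sigma+(1-t)\sigma_0$, $0\le t\le1$. Let $B_t$ be the operator $B$ with permeability $\sigma_t$. On $\Gamma$ put
\[
\lambda=e^{-N\theta},\qquad \widetilde m=m+\frac{\lambda^2\ell^2}{4\rho},\qquad
\omega=\frac{2\widetilde m\rho(\sigma+\sigma_0)}{\lambda}>0,\qquad \varsigma=\omega-\frac{\lambda\ell}2 .
\]
For $z\ge0$ and $0\le t\le1$ define
\[
\cT_b^{z,t}\phi=\bigl((L-b:D^2+zX+mz^2)\phi,\ \ (B_t+z\varsigma)\phi+t\sigma\av\phi,\ \ (\p_\cA+z+t\Lambda)\phi\bigr).
\]
Then $\cT_b^{0,1}=\cT_b$.

\subsection{Energy estimates for the linearized problem}

\begin{lemma}\label{energy}
There is $\delta_*>0$, independent of $z$ and $t$, with the following property. Let $b$ be smooth with $\|b\|_{H^k(G)}\le\delta_*$ and $1\le j\le k$, or let $b=0$ and $j=0$. Then for all $\phi\in C^\infty(\overline G)$,
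\begin{equation}\label{apriori}
\tn\phi_j\le C_z\bigl(\|\cT_b^{z,t}\phi\|_{\cY_j}+\|\phi\|_{L^2(G)}\bigr),
\end{equation}
where $C_z$ does not depend on $b$.
\end{lemma}

\begin{proof}
Put $(f,g,h)=\cT_b^{z,t}\phi$, $T=D^{j+1}\phi$, $\phi_\alpha=Z^\alpha\phi$ and
\[
\mathfrak r=\|(f,g,h)\|_{\cY_j}+(1+z)^2\|\phi\|_{H^{j+3/4}(G)}+\|b\|_{H^k}\tn\phi_j .
\]
The middle term controls all derivatives of $\phi$ of order at most $j$, in $L^2(G)$ and in $L^2(\p G)$. The constants $c,C$ below do not depend on $z,t,b$. Since $k>n/2+1$, we have $\|b\|_{C^1}\le C\|b\|_{H^k}$, and for $j\ge1$ the product and commutator inequalities give
\begin{equation}\label{moser}
\|b:D^2\phi\|_{H^{j-1}}+\|Z^\alpha(b:D^2\phi)-b:D^2\phi_\alpha\|_{L^2}\le C\|b\|_{H^k}\|\phi\|_{H^{j+1}}\le C\mathfrak r .
\end{equation}

\emph{The subsonic region.} Near the compact set $\overline G\setminus O$ the operator $L$ is elliptic. There the oblique derivative operator $B_t$ on $\Gamma$ and the operator $\p_\cA+t\Lambda$ on $S$ satisfy the complementing condition. Moving all other terms to the right side, we obtain from \eqref{moser} and the local elliptic estimates \cite[Chapter 20]{Ho}
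\begin{equation}\label{ell}
\|\phi\|_{H^{j+1}(G\setminus O)}\le C\mathfrak r .
\end{equation}
For $j=0$ this is obtained by testing the equation with $\chi_1^2\phi$, where the cutoff $\chi_1$ equals $1$ on $\overline G\setminus O$ and vanishes near $\Sigma$. One uses $\Lambda\ge0$ and integrates $\chi_1^2\sigma_t\rho\,\phi\,u\cdot\nabla\phi$ by parts on $\Gamma$.

\emph{The multiplier.} Apply $Z^\alpha$ to the equation in $G$, multiply by $X\phi_\alpha$, integrate, and sum over $\alpha$. The contribution of $zX\phi$ is $z\sum\|X\phi_\alpha\|_{L^2}^2\ge0$, plus a commutator term. The operator $[Z^\alpha,X]$ has order $j$, so this term and the contributions of $mz^2\phi$ and $f$ are bounded by $C\mathfrak r\tn\phi_j$. Since $b$ is symmetric, the integration by parts that gave \eqref{identity} also gives
\[
\Bigl|\int_G(b:D^2\phi_\alpha)\,X\phi_\alpha\Bigr|\le C\|b\|_{C^1}\tn\phi_j^2\le C\mathfrak r\tn\phi_j .
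\]
Together with \eqref{moser}, \eqref{identity} and $Z^\alpha L\phi=L\phi_\alpha+[Z^\alpha,L]\phi$, this yields
\[
\sum_\alpha\int_G\Bigl(K_X(T_\alpha)+C_\alpha(T)\,X\cdot T_\alpha\Bigr)+\sum_\alpha\int_\Gamma\mathcal G_X(\nabla\phi_\alpha)\le C\mathfrak r\tn\phi_j .
\]
Here we used that $\nabla\phi_\alpha-T_\alpha$ contains only derivatives of order at most $j$.

On $O$ the total integrand of the first sum is $e^{-N\theta}(\mathcal Q_N(T)-N|\tr T|^2)$. For $j\ge1$, differentiating the equation $j-1$ times and using \eqref{moser} gives $\|\tr T\|_{L^2(G)}\le C\mathfrak r$. By Proposition \ref{positive} and \eqref{ell}, the first sum is therefore at least $c\|T\|_{L^2(G)}^2-C\mathfrak r^2$.

The fields $Z_l$ are tangent to $\Gamma$ and $[Z^\alpha,B_t]$ has order $j$. Hence $\|B_t\phi_\alpha\|_{L^2(\Gamma)}\le C\mathfrak r$. By \eqref{bdry}, the second sum is at least $c\|\nabla\phi\|_{H^j(\Gamma)}^2-C\mathfrak r^2$.

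We conclude that $\tn\phi_j^2\le C\mathfrak r\tn\phi_j+C\mathfrak r^2$, so $\tn\phi_j\le C\mathfrak r$. If $C\delta_*\le\frac12$, the last term of $\mathfrak r$ is absorbed. Interpolating $H^{j+3/4}$ between $L^2$ and $H^{j+1}$ gives \eqref{apriori}.
\end{proof}

\subsection{Solvability of the linearized problem}

For $b$ and $j$ as in Lemma \ref{energy}, let $\cD_j$ be the completion of $C^\infty(\overline G)$ in the norm $\tn\phi_j+\|(L-b:D^2)\phi\|_{H^j(G)}$. It does not depend on $z$, $t$ or $\sigma$, and $H^{j+2}(G)\subset\cD_j\subset H^{j+1}(G)$. For $j=0$ the conormal derivative on $\p G$ is determined by $\phi$ and $L\phi$ through Green's formula, and is bounded in $H^{-1/2}$. The operators $\cT_b^{z,t}:\cD_j\to\cY_j$ are bounded, and they are continuous in $(z,t)$ in the operator norm.

\begin{proposition}\label{index}
After decreasing $\delta_*$, the operator $\cT_b:\cD_j\to\cY_j$ is Fredholm of index zero for all $b$ and $j$ as in Lemma \ref{energy}.
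\end{proposition}

\begin{proof}
By \eqref{apriori} and the compactness of $\cD_j\subset L^2(G)$, each $\cT_b^{z,t}$ has closed range and finite-dimensional kernel. The index is constant along a continuous family of such operators \cite[Chapter IV, \S5]{Kato}. So it suffices to show that $\cT_b^{z,0}$ is bijective for one large $z$, which may depend on $b$.

We use the following theorem \cite{Sa}, \cite[Chapter 7]{CP}, in the form obtained by Laplace transformation in time. Consider a second order strictly hyperbolic operator on $\R\times G$ with noncharacteristic boundary, and a first order boundary operator satisfying the uniform Lopatinskii condition. Suppose that all coefficients are smooth and independent of time, and let $i\ge1$. If the time derivative is replaced by a sufficiently large number $z$, then the resulting problem has, for smooth data, a unique solution in $H^1(G)$, and this solution belongs to $H^i(G)$.

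The operator $\cT_b^{z,0}$ arises in this way from $m\p_\tau^2+X\p_\tau+L-b:D^2$, with boundary operators $B_0+\varsigma\p_\tau$ on $\Gamma$ and $\p_\cA+\p_\tau$ on $S$. (Here $B_0$ is $B_t$ at $t=0$.) The hypotheses of the theorem are open conditions on the principal coefficients, so we need only check them for $b=0$. Strict hyperbolicity is \eqref{hyp}, and $\cA(\nu)>0$ on $\p G$.

Freeze the coefficients at a point of $\Gamma$, where $X=\lambda(u+\ell\nu)$. Consider solutions $\exp(z\tau+i\eta\cdot x+\mu\,\nu\cdot x)$ with $\eta$ real and tangent and $\operatorname{Re}z>0$. Put
\[
\zeta=z+\frac{i\lambda\,u\cdot\eta}{2\widetilde m},\qquad
Q(\eta)=\cA(\eta)+\frac{\lambda^2(u\cdot\eta)^2}{4\widetilde m}.
\]
The minimum of the left side of \eqref{hyp} over $\xi\in\eta+\R\nu$ equals $4mQ(\eta)$, so $Q$ is positive definite. The solution that decays into the fluid is given by
\[
\rho\mu=\tfrac12\lambda\ell z+\sqrt{\rho(\widetilde m\zeta^2+Q(\eta))},
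\]
where the square root has positive real part. On it the boundary operator takes the value
\[
\rho\mu+i\rho(\sigma+\sigma_0)\,u\cdot\eta+\varsigma z=\sqrt{\rho(\widetilde m\zeta^2+Q(\eta))}+\omega\zeta .
\]
The continuous extension of this expression to $\operatorname{Re}\zeta\ge0$, $(\zeta,\eta)\ne0$ has no zero. Indeed both terms have nonnegative real part. When both are purely imaginary, $\zeta\ne0$ and their imaginary parts do not have opposite signs. On $S$ we have $X=0$, and the boundary symbol has the same form with $\zeta=z$. This proves the uniform Lopatinskii condition.

Take $i=j+2$. Then $\cT_b^{z,0}$ is injective on $\cD_j$, and its closed range contains all smooth data. So it is bijective.
\end{proof}

\begin{lemma}\label{solve}
Let $\sigma$ be nondegenerate. There are $\delta_1,C>0$ such that for every symmetric $b$ with $\|b\|_{H^k(G)}\le\delta_1$,
\begin{equation}\label{low}
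\tn\phi_{k-1}\le C\|\cT_b\phi\|_{\cY_{k-1}}\qquad\text{for all }\phi\in H^{k+1}(G),
\end{equation}
and for every $y\in\cY_k$ the equation $\cT_b\phi=y$ has a unique solution with $\tn\phi_k\le C\|y\|_{\cY_k}$.
\end{lemma}

\begin{proof}
Let $j\in\{k-1,k\}$. We claim that $\tn\phi_j\le C\|\cT_b\phi\|_{\cY_j}$ for smooth $\phi$ and small smooth $b$. Otherwise there are $b_i\to0$ in $H^k$ and $\phi_i$ with $\tn{\phi_i}_j=1$ and $\cT_{b_i}\phi_i\to0$ in $\cY_j$. A subsequence converges weakly in $H^{j+1}(G)$ and strongly in $L^2(G)$ to a solution of $\cT\phi=0$. This solution lies in $H^2(G)$ and is nonzero by \eqref{apriori}, which contradicts nondegeneracy.

The estimate \eqref{low} follows from the claim by density. For smooth $b$, the claim and Proposition \ref{index} show that $\cT_b:\cD_k\to\cY_k$ is bijective, with a uniformly bounded inverse. For general $b$, approximate it in $H^k$ by smooth matrices and take a weak limit of the solutions. Uniqueness follows from \eqref{low}.
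\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $J=D\Psi$ and $F_\Psi(x,\xi)=(\det J)\,J^{-1}F(J^{-T}\xi)$. The matrix $\p_\xi F_\Psi$ is symmetric. In $G$ we write $v\circ\Psi=J^{-T}(u+\nabla\phi)$ and $\pi=\av\phi$, and we solve
\begin{equation}\label{pulled}
\begin{cases}
\dv F_\Psi(x,u+\nabla\phi)=0&\text{in }G,\\
F_\Psi(x,u+\nabla\phi)\cdot\nu=j_\Psi\,\sigma\,\bigl(p(J^{-T}(u+\nabla\phi))-P-\av\phi\bigr)&\text{on }\Gamma,\\
(F(u+\nabla\phi)-F(u))\cdot\nu=\mathcal N(\phi|_S,U)&\text{on }S,
\end{cases}
\end{equation}
where $j_\Psi$ is the surface Jacobian of $\Psi$ on $\Gamma$. Put $b(\phi)=\p_\xi F_\Psi(x,u+\nabla\phi)-\cA$. Since $F'(u)=\cA$ and $p'(u)=-\rho u$, the system \eqref{pulled} has the form
\[
\cT_{b(\phi)}\phi=\mathcal R(\phi).
\]
The first two components of $\mathcal R$ depend on $\phi$ only through $\nabla\phi$ and $\av\phi$. The third is
\[
\mathcal N(\phi|_S,U)+\Lambda\phi-\bigl(F(u+\nabla\phi)-F(u)-\cA\nabla\phi\bigr)\cdot\nu .
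\]
When $\varepsilon=0$, all three vanish to second order at $\phi=0$. Let $\mathcal X_r=\{\phi:\tn\phi_k\le r\}$ with $r$ small. By Lemma \ref{exterior} and the algebra property of $H^{k-1}$ and $H^k$, for $\phi,\phi'\in\mathcal X_r$ we have
\begin{gather*}
\|b(\phi)\|_{H^k}\le C(\varepsilon+r),\qquad \|\mathcal R(\phi)\|_{\cY_k}\le C(\varepsilon+\tn\phi_k^2),\\
\|b(\phi)-b(\phi')\|_{H^{k-1}}\le C\tn{\phi-\phi'}_{k-1},\qquad
\|\mathcal R(\phi)-\mathcal R(\phi')\|_{\cY_{k-1}}\le C(\varepsilon+r)\tn{\phi-\phi'}_{k-1}.
\end{gather*}
The nonlinear terms on $\Gamma$ cause no loss of derivatives, because $\tn\phi_k$ contains the $H^k(\Gamma)$ norm of the full gradient.

Define $\mathcal M\phi$ by $\cT_{b(\phi)}\mathcal M\phi=\mathcal R(\phi)$. By Lemma \ref{solve}, $\mathcal M$ maps $\mathcal X_r$ into itself if first $r$ and then $\varepsilon_0$ are chosen small. Moreover
\[
\cT_{b(\phi)}(\mathcal M\phi-\mathcal M\phi')=\mathcal R(\phi)-\mathcal R(\phi')+\bigl((b(\phi)-b(\phi')):D^2\mathcal M\phi',\,0,\,0\bigr),
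\]
so \eqref{low} gives $\tn{\mathcal M\phi-\mathcal M\phi'}_{k-1}\le C(\varepsilon+r)\tn{\phi-\phi'}_{k-1}$. The set $\mathcal X_r$ is complete for $\tn\cdot_{k-1}$. Hence $\mathcal M$ has a unique fixed point $\phi\in\mathcal X_r$. It satisfies $\tn\phi_k\le C(\varepsilon+r\tn\phi_k)$, and so $\tn\phi_k\le C\varepsilon$.

Define $v$ in $E$ by Lemma \ref{exterior}. The potential and the normal mass flux are continuous across $S$, so $v$ is a weak solution there. It is subsonic near $S$, and therefore smooth there by elliptic regularity. The mass flux through $S$ vanishes, hence so does the flux through $\Gamma'$. This proves existence and \eqref{mainest}.

Conversely, take any solution for which the left side of \eqref{mainest} is small, and normalize its potential by $\av\phi=\pi$. In $E$ it is the flow of Lemma \ref{exterior}, and in $G$ it gives a fixed point of $\mathcal M$ in $\mathcal X_r$. This proves uniqueness.

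Finally, $(\nabla M)_\perp\ne0$ on the whole compact sonic set of $u$, by (H2) and \eqref{curv}. Since $H^k\subset C^1$, the flow $v\circ\Psi$ is $C^1$ close to $u$, and the remaining assertions follow. \qed

\section{Nondegenerate permeabilities}\label{sec4}

In this section $b=0$. We first show that a solution in the pocket is determined by its values in the subsonic region.

\begin{lemma}\label{ucp}
Let $\phi\in\cD_0$ satisfy $L\phi=0$ in $G$ and $B\phi=\beta\phi$ on $\Gamma$, where $\beta$ is bounded. If $\phi=0$ in $G\setminus\Sigma$, then $\phi=0$.
\end{lemma}

\begin{proof}
The identity \eqref{identity} extends to $\cD_0$ by continuity. We apply it with $X=e^{-N\theta}Y$ for arbitrary $N\ge N_0$. All integrands are supported in $\Sigma$. By Proposition \ref{positive} with $j=0$ and by \eqref{bdry},
\[
\int_Ge^{-N\theta}|\nabla\phi|^2+\int_\Gamma e^{-N\theta}|\nabla\phi|^2\le C\int_\Gamma e^{-N\theta}\phi^2,
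\]
with $C$ independent of $N$. Integration by parts on $\Gamma$ gives
\[
N\int_\Gamma q^2e^{-N\theta}\phi^2=\int_\Gamma e^{-N\theta}\bigl(2\phi\,u\cdot\nabla\phi+\phi^2\dv_\Gamma u\bigr).
\]
As $q$ is bounded below on $\Sigma$, it follows that $\int_\Gamma e^{-N\theta}\phi^2\le CN^{-1}\int_\Gamma e^{-N\theta}|\nabla\phi|^2$ for large $N$. Thus $\nabla\phi=0$, and so $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
\emph{Openness.} We claim that $\sigma$ is nondegenerate if and only if $\cT:\cD_0\to\cY_0$ is bijective. One direction follows from $H^2(G)\subset\cD_0$. Conversely, if $\cT$ is injective on $H^2(G)$, then it maps $\cD_1$ onto $\cY_1$ by Proposition \ref{index}. Its range on $\cD_0$ is then dense and closed, and its index is zero. This proves the claim. Since $\cT$ depends continuously on $\sigma$, nondegeneracy is an open condition.

\emph{The cokernel.} For $y=(f,g,h)\in\cY_0$ and $\psi\in\cD_0$ put $[y,\psi]=\int_Gf\psi+\int_\Gamma g\psi+\int_Sh\psi$. Green's formula gives $[\cT\phi,\psi]=[\cT^*\psi,\phi]$ for $\phi,\psi\in\cD_0$, where
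\[
\cT^*\psi=\bigl(L\psi,\ \ \rho\,\p_\nu\psi-\dv_\Gamma(\sigma\rho u\psi)+\av{\sigma\psi},\ \ \p_\cA\psi+\Lambda\psi\bigr).
\]
The reversed flow $-u$ also satisfies (H1), (H2) and \eqref{threshold}, and it has the same operator $L$. Up to a compact term, $\cT^*$ is the operator $\cT$ of the reversed flow, so it has index zero on $\cD_0$. Since $\ker\cT^*$ annihilates the range of $\cT$, we have $\dim\ker\cT^*\le\dim\ker\cT$. The opposite inequality follows in the same way. Thus both kernels have the same dimension $d$, and $\ker\cT^*$ is the full annihilator of the range of $\cT$. Also $\cT1=(0,\sigma,0)$, so $\av{\sigma\psi}=0$ for $\psi\in\ker\cT^*$.

\emph{Lowering the dimension.} Suppose $d\ge1$, and take nonzero $\phi\in\ker\cT$ and $\psi\in\ker\cT^*$. They are smooth up to the wall in the subsonic region. Let $\Gamma_0\subset\Gamma\setminus\Sigma$ be an open neighborhood of $x_s$ in $\Gamma$, and put
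\[
a=\rho\,u\cdot\nabla\phi+\av\phi .
\]
We claim that $a\psi$ does not vanish identically on $\Gamma_0$. We use the unique continuation theorem for second order elliptic operators with smooth real coefficients \cite[Section 17.2]{Ho}. It implies that a solution of $L\phi=0$ in the connected set $G\setminus\Sigma$, with zero Cauchy data on an open part of $\Gamma_0$, vanishes in $G\setminus\Sigma$.

Suppose first that $a\equiv0$ on $\Gamma_0$. Evaluating at $x_s$ gives $\av\phi=0$, so $u\cdot\nabla\phi=0$ on $\Gamma_0$. The field $u|_\Gamma$ is locally the gradient of a function with an isolated critical point and a local minimum at $x_s$. So all wall streamlines near $x_s$ stay in $\Gamma_0$ and tend to $x_s$ in backward time. Hence $\phi=\phi(x_s)$ on $\Gamma$ near $x_s$, and the boundary condition gives $\p_\nu\phi=0$ there. By unique continuation, $\phi=\phi(x_s)$ in $G\setminus\Sigma$. Lemma \ref{ucp}, applied to $\phi-\phi(x_s)$, shows that $\phi$ is constant. Since $\av\phi=0$, we get $\phi=0$, a contradiction.

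So $a\ne0$ on some open part of $\Gamma_0$. If $a\psi\equiv0$, then $\psi$ vanishes on this part, and so does $\p_\nu\psi$ by the boundary condition. Hence $\psi=0$ in $G\setminus\Sigma$. Lemma \ref{ucp} for the reversed flow, with $\beta=\dv_\Gamma(\sigma\rho u)$, gives $\psi=0$. This contradiction proves the claim.

We can therefore choose $0\le\dot\sigma\in C_c^\infty(\Gamma_0)$ with $\int_\Gamma\dot\sigma\,a\psi\ne0$. For $s\ge0$ the permeability $\sigma+s\dot\sigma$ is admissible. Its operator is $\cT+s\dot\cT$, where $\dot\cT\phi'=(0,\dot\sigma(\rho\,u\cdot\nabla\phi'+\av{\phi'}),0)$. Let $(\phi_i)$ and $(\psi_l)$ be bases of $\ker\cT$ and $\ker\cT^*$. By the Lyapunov--Schmidt reduction, for small $s$ the kernel of $\cT+s\dot\cT$ is isomorphic to the kernel of a $d\times d$ matrix with entries
\[
s\,[\dot\cT\phi_i,\psi_l]+O(s^2).
\]
This matrix is nonzero for small $s>0$, because $[\dot\cT\phi,\psi]\ne0$. So the dimension of the kernel drops. After at most $d$ arbitrarily small steps of this kind, we reach a nondegenerate permeability.
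\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take a nonnegative smooth function supported in the given neighborhood and positive on $\Sigma\cap\Gamma$. Its small positive multiples are admissible by (H2). Now apply Theorems \ref{generic} and \ref{main}.
\end{proof}

\end{document}
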